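\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}

\title{Bounding discrete Darboux polynomials to decide whether a planar rational map has a first integral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The method of discrete Darboux polynomials finds the rational first integrals of a map up to a degree chosen by the user. We remove this choice for planar maps. If a non-invertible planar rational map of degree $e$ has a first integral with irreducible general level curve, then that integral has degree at most $2^{8100(\log_2e)^2}$. Together with the known classification of birational maps, this gives an algorithm that decides whether any dominant planar rational map with algebraic coefficients has a rational first integral.
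\end{abstract}

\section{Introduction}
Poincar\'e observed that the search for a rational first integral of a planar ordinary differential equation (ODE) becomes a finite problem once the degree of the integral is bounded.

\medskip\noindent In this paper we obtain such a bound in discrete time, for all non-invertible rational maps of the plane. We first recall the situation for ODEs.

\subsection{Degree bounds (ODE case)}
The linear system $\dot x=qx$, $\dot y=py$, with $p>q>0$ coprime, has the integral $y^q/x^p$ and none of lower degree. So the degree of an ODE does not bound the degree of its integral. Nevertheless, Huang, Liu and Zhang \cite{HLZ} have recently given an algorithm that decides whether a planar polynomial ODE with algebraic coefficients has a rational first integral.

\subsection{Degree bounds (mapping case)}
Let $\phi$ be a dominant rational map of the complex projective plane, given by a triple $\Phi$ of coprime forms of degree $e$. Let $\delta$ be the number of preimages of a general point. We call $\phi$ \emph{non-invertible} if $\delta\ge2$.

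\medskip\noindent A \emph{first integral} is a non-constant rational function $I=P/Q$ with $I\circ\phi=I$. Its degree is the common degree of the coprime forms $P$ and $Q$. It is \emph{primitive} if its general level curve is irreducible.

\medskip\noindent The forms $P$ and $Q$ are discrete Darboux polynomials with a common cofactor. Celledoni et al.\ \cite{C1,C2} compute them by linear algebra, using an ansatz for the cofactor. Their method needs a prescribed degree, so an unsuccessful search does not show that there is no integral. For birational maps this difficulty is real. For each positive integer $a$, the quadratic map
\begin{equation}\label{ex}
x'=x+1,\qquad y'=\frac{x+a}{x}\,y
\end{equation}
has the primitive integral $y/(x(x+1)\cdots(x+a-1))$, of degree $a$.

\subsection{The bound}
Non-invertible maps behave differently from both ODEs and birational maps.

\begin{theorem}\label{main}
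Let $\phi$ be a non-invertible dominant rational map of the plane, of degree $e$. The degree $d$ of any primitive first integral of $\phi$ satisfies
\[
d\le 2^{8100(\log_2e)^2}.
\]
\end{theorem}

\begin{theorem}\label{decide}
There is an algorithm that takes a dominant rational map $\phi$ of the plane with algebraic coefficients, decides whether it has a first integral, and outputs one if it does.

Suppose that $\phi$ is non-invertible, is defined over a number field of degree $\kappa$, and has a first integral. Then all its first integrals are rational functions of a single one, whose degree is at most $p\,2^{8100(p\log_2e)^2}$ with $p=8\kappa^2$. Over $\mathbb Q$ one can take $p=6$.
\end{theorem}

\noindent Comments:
\begin{enumerate}
\item The bound in Theorem \ref{main} does not depend on the coefficients of the map.
\item Theorem \ref{main} fails for birational maps, by (\ref{ex}). It also fails for non-invertible maps in dimension three, as one sees by appending $z'=z^2$ to (\ref{ex}).
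\item Some dependence on $\kappa$ in Theorem \ref{decide} is necessary. If $\zeta$ is a root of unity of order $p$, the integrals of $(x,y)\mapsto(\zeta x,y^2)$ are the functions of $x^p$.
\end{enumerate}

\section{Bounding the degree of first integrals of non-invertible maps}
In this section we prove Theorem \ref{main}. Fix $\phi$ with $\delta\ge2$ and a primitive first integral $I$ of degree $d$. We show that if $d$ is large, then every level curve of $I$ is close, in a suitable metric, to a single totally invariant divisor. From this we construct a non-constant rational function of degree less than $1$.

\subsection{Divisors and intersection numbers}
A \emph{model} is a surface obtained from $\PP^2$ by point blow-ups, on which $I$ is a morphism to $\PP^1$. Its fibres are connected, since $I$ is primitive. We identify numerical classes of real divisors on different models by pull-back. They form a vector space $\NN$ with an intersection form, on which $\phi^*$ acts (cf.\ \cite{BFJ}). If $H$ is the class of a line and $F$ the class of a fibre, then
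\[
H^2=1,\quad F^2=0,\quad H\cdot F=d,\quad H\cdot\phi^*H=e,\quad \phi^*F=F,\quad \phi^*A\cdot\phi^*B=\delta\,A\cdot B .
\]
Since $eH-\phi^*H$ is effective and $F$ is nef, $ed\ge\phi^*H\cdot F=\delta d$. Hence $2\le\delta\le e$.

\medskip\noindent By the Hodge index theorem, $|A|:=\sqrt{-A^2}$ is a Euclidean seminorm on $F^\perp$, with kernel $\mathbb RF$.

\medskip\noindent A \emph{prime divisor} $v$ is an irreducible curve on some model, identified with its strict transforms, or equivalently a divisorial valuation of $\CC(x,y)$. It is \emph{visible} if it is a curve in $\PP^2$, and \emph{exceptional} otherwise. The number $A\cdot v$ can be computed on any model carrying both $A$ and $v$. In particular $H\cdot v$ is the degree of $v$ if $v$ is visible, and is $0$ otherwise.

\medskip\noindent Restriction of valuations defines the prime divisor $\phi(v)$, with a ramification index $r_v$ and a residue degree $s_v$. The degree formula and the projection formula read
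\begin{equation}\label{proj}
\sum_{\phi(v)=w}r_vs_v=\delta,\qquad \phi^*A\cdot v=s_v\,A\cdot\phi(v).
\end{equation}
The map $\phi$ becomes a morphism to $\PP^2$ after blowing up its base points, of which there are at most $e^2$. Every preimage of a visible divisor lies on the resulting surface. Hence
\begin{equation}\label{leaves}
\text{at most $e^2$ visible divisors have an exceptional preimage.}
\end{equation}

\subsection{Fibres as electrical networks}
Fix $b\in\PP^1$. Let $S_b$ be the set of prime divisors lying in the fibre $I=b$ of some model, and let $m_v$ be the multiplicity of $v$ in that fibre. The map $\phi$ preserves $S_b$, and $m_v=r_vm_{\phi(v)}$.

\medskip\noindent We call a real divisor \emph{vertical} if it is supported in fibres. A vertical divisor $V$ over $b$ is regarded as the function $V(v)=\operatorname{ord}_v(V)/m_v$ on $S_b$. Then $F$ is the constant $1$, and $\phi^*V=V\circ\phi$. On a model carrying $V$, the relations $F\cdot v=0$ give
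\begin{equation}\label{energy}
|V|^2=\sum_{\{v,w\}}m_vm_w\,(v\cdot w)\,\big(V(v)-V(w)\big)^2,
\end{equation}
where the sum is over pairs of distinct components of the fibre. This is the energy of a finite connected network (cf.\ \cite{Z}).

\medskip\noindent A \emph{measure} is a finite real combination of unit masses $[v]$, $v\in S_b$. Put
\[
\phi_*[v]=[\phi(v)],\qquad \phi^*[w]=\sum_{\phi(v)=w}r_vs_v[v].
\]
A class $A\in\NN$ has the \emph{curvature} $c_b(A)=\sum_{v\in S_b}m_v(A\cdot v)[v]$, a measure of mass $A\cdot F$. By (\ref{proj}),
\[
A\cdot V=\int V\,dc_b(A),\qquad c_b(\phi^*A)=\phi^*c_b(A).
\]

\noindent A \emph{potential} of a measure $\alpha$ of mass zero is a vertical divisor $G_\alpha$ over $b$ with $c_b(G_\alpha)=-\alpha$. By (\ref{energy}) it exists on any model containing the support of $\alpha$, and it is unique up to a constant. Define the inner product
\[
\langle\alpha,\beta\rangle=\int G_\alpha\,d\beta=-G_\alpha\cdot G_\beta ,
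\]
with norm $\|\cdot\|$. Then $|\int V\,d\alpha|\le|V|\,\|\alpha\|$. Since $G_\alpha\circ\phi$ is a potential of $\phi^*\alpha$, the operators $\phi^*$ and $\phi_*$ are adjoint, and
\begin{equation}\label{scale}
\|\phi^*\alpha\|=\sqrt\delta\,\|\alpha\|,\qquad \|\phi_*\alpha\|\le\sqrt\delta\,\|\alpha\|.
\end{equation}

\begin{lemma}\label{max}
Let $o,v,w\in S_b$, let $\alpha$ be a probability measure, and put $\beta=\phi^*[o]-\delta[o]$.
\begin{enumerate}
\item[(i)] $0\le\langle[v]-[o],[w]-[o]\rangle\le\|[v]-[o]\|^2$. In particular, the potential of $\alpha-[o]$ that vanishes at $o$ is non-negative.
\item[(ii)] $\alpha(v)\,\|[v]-[o]\|\le\|\alpha-[o]\|$.
\item[(iii)] The potential $E$ of $\beta$ with $E(o)=0$ satisfies $0\le E\le\|\beta\|^2$.
\item[(iv)] If $\phi(w)=v$, then $\|[w]-[o]\|^2\le\|[v]-[o]\|^2+\|\beta\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the maximum principle on a network containing $o$, $v$ and $w$, a potential of $[v]-[o]$ is smallest at $o$ and largest at $v$.

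(ii) By (i), $\langle\alpha-[o],[v]-[o]\rangle\ge\alpha(v)\|[v]-[o]\|^2$. Now apply Cauchy--Schwarz.

(iii) We have $\beta=\sum_{\phi(u)=o}r_us_u([u]-[o])$. So (i) gives $0\le E\le\sum r_us_u\|[u]-[o]\|^2\le\|\beta\|^2$.

(iv) Let $G$ be a potential of $[v]-[o]$. Then $G\circ\phi$ is a potential of $(\phi^*[v]-\delta[o])-\beta$. By (i) and (iii),
\begin{align*}
\|[v]-[o]\|^2\ge G(\phi(w))-G(\phi(o))&=\langle\phi^*[v]-\delta[o],[w]-[o]\rangle-E(w)\\
&\ge\|[w]-[o]\|^2-\|\beta\|^2 .\qedhere
\end{align*}
\end{proof}

\subsection{An almost totally invariant divisor in each fibre}
The probability measure $\nu_b=c_b(H)/d$ is supported on the components of the plane curve $I=b$. We call these its \emph{atoms}. Each has mass at least $1/d$. Put
\[
a_b=\|\phi^*\nu_b-\delta\nu_b\|.
\]
Let $j$ be the least integer such that
\begin{equation}\label{j}
2^j>2e^2\log_2(18d^2),
\end{equation}
and put $\Lambda=2^{11j^2}$. Note that $j\ge6$ and $\delta\le e<2^{j/2}$.

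\begin{proposition}\label{local}
For every $b$ there is $o_b\in S_b$ with
\[
\|\nu_b-[o_b]\|\le\Lambda a_b,\qquad \|\phi^*[o_b]-\delta[o_b]\|\le\Lambda a_b .
\]
\end{proposition}

\begin{proof}
We drop the index $b$. By (\ref{scale}), the operator $T=\phi^*/\delta$ multiplies distances between measures of mass one by $\delta^{-1/2}$. It therefore has a unique fixed point $\mu$ in the completion of this affine space. Write
\[
h(\alpha)=\|\alpha-\mu\|,\qquad h(v)=h([v]),\qquad \eta=h(\nu),\qquad h_*=\inf_{v\in S_b}h(v).
\]
Then $h(T\alpha)=\delta^{-1/2}h(\alpha)$ and $\eta\le\|T\nu-\nu\|/(1-\delta^{-1/2})\le4a/\delta$.

For an atom $v$ and any $o$, Lemma \ref{max}(ii) gives $h(v)\le h(o)+(\eta+h(o))/\nu(v)$. Hence
\begin{equation}\label{atom}
\nu(v)\,h(v)\le\eta+2h_* .
\end{equation}
It suffices to prove
\begin{equation}\label{goal}
h_*\le2^{41j^2/4}\,\eta .
\end{equation}
Indeed, there is then an $o$ with $h(o)\le\Lambda\eta/8$. This follows from the definition of $h_*$ if $\eta>0$, and from (\ref{atom}) if $\eta=0$. For this $o$ we have $\|\nu-[o]\|\le\eta+h(o)\le\Lambda a$ and $\|\phi^*[o]-\delta[o]\|\le2\delta h(o)\le\Lambda a$.

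To prove (\ref{goal}) we may assume $h_*>\eta$. Then every atom satisfies $h(v)\le3h_*/\nu(v)\le3dh_*$.

\medskip\noindent\emph{Step 1: the number $N$ of atoms is less than $2^j$.}
Call an atom $w$ \emph{plain} if it has exactly one preimage $v$, and $v$ is an atom. In that case $T[w]=[v]$, so $h(v)=\delta^{-1/2}h(w)$. On atoms, $h$ lies between $h_*$ and $3dh_*$. So if we start at any atom and pass to the preimage for as long as the current atom is plain, we reach a non-plain atom in at most $\log_2(9d^2)$ steps.

A non-plain atom has an exceptional preimage, or has at least two preimages that are atoms. By (\ref{leaves}) there are at most $e^2$ of the first kind. Each atom has only one image, so the atoms of the second kind are no more numerous than the atoms having no atom as a preimage. The latter are of the first kind. Thus there are at most $2e^2$ non-plain atoms, and
\[
N\le2e^2\big(1+\log_2(9d^2)\big)<2^j .
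\]

\noindent\emph{Step 2: the heaviest atom has many separated preimages.}
Let $o_0$ be an atom with $\nu(o_0)\ge1/N$, so that $h(o_0)\le3Nh_*$. Let $\ell$ be the least integer with $\delta^\ell\ge2^{6j}$, and put $K=j\ell$. Then
\[
K\le6j^2,\qquad \delta^K\le2^{13j^2/2}.
\]
Suppose $\phi^k(w)=o_0$ with $0\le k\le K$. Lemma \ref{max}(iv) gives $\|[w]-[o_0]\|\le2\delta\sqrt K\,h(o_0)$. Since $j\ge6$, it follows that
\[
h(w)\le9\delta N\sqrt K\,h_*\le9\sqrt6\,j\,2^{3j/2}h_*\le2^{3j-1}h_* .
\]
Hence $h(T^\ell[w])\le h_*/2$. Take any $u\in\phi^{-\ell}(w)$. As $h(u)\ge h_*$, we have $\|T^\ell[w]-[u]\|\ge h_*/2$. The measure $T^\ell[w]$ is a convex combination of unit masses on $\phi^{-\ell}(w)$. So some $u'\in\phi^{-\ell}(w)$ satisfies $\|[u']-[u]\|\ge h_*/2$.

Starting from $o_0$, replace each divisor $w$ by such a pair $u,u'$, and do this $j$ times. We obtain $2^j$ elements of $\phi^{-K}(o_0)$. Any two of them are sent to one of the chosen pairs by some $\phi^k$ with $k<K$. By (\ref{scale}) their distance is at least $2\rho$, where
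\[
\rho=\delta^{-K/2}h_*/4 .
\]
Since $N<2^j$, one of these elements, say $w$, is at distance at least $\rho$ from every atom.

\medskip\noindent\emph{Step 3: a test function.}
Work on a model containing the supports of $\nu$ and $T^K\nu$. For each atom $v$, let $W_v$ be the potential of $[v]-[w]$ vanishing at $w$, divided by $\|[v]-[w]\|^2$. Then $W_v\ge0$, $W_v(v)=1$ and $|W_v|\le1/\rho$. On the components of the fibre put
\[
W=\max\Big(0,\;1-\sum_vW_v\Big).
\]
This function equals $1$ at $w$ and vanishes at the atoms. By (\ref{energy}), truncation does not increase energy, so $|W|\le N/\rho$. The mass of $T^K\nu$ at $w$ is at least $\delta^{-K}/N$, and $\|T^K\nu-\nu\|\le2\eta$. Therefore
\[
\frac{\delta^{-K}}{N}\le\int W\,d(T^K\nu-\nu)\le\frac{2N\eta}{\rho}.
\]
This gives $h_*\le8N^2\delta^{3K/2}\eta\le2^{2j+3+39j^2/4}\eta$, which implies (\ref{goal}).
\end{proof}

\subsection{Curves of periodic points}
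The generic fibre of $I$ is a smooth, geometrically irreducible curve $\mathcal C$ over $\CC(I)$. Its closed points are the non-vertical prime divisors. The map $\phi$ induces a self-map $g$ of $\mathcal C$ of degree $\delta$. By Riemann--Hurwitz, $\mathcal C$ has genus $0$ or $1$.

\medskip\noindent For $i=1,2,3$, let $Z_i$ be the sum of the geometric points of exact period $i+5$ under $g$. This is a divisor on $\mathcal C$ with $g_*Z_i=Z_i$. Let $n_i$ be its degree.

\begin{lemma}\label{periodic}
We have $1\le n_i\le3\delta^{i+5}$. There is a positive integer $q\le3\delta$ such that all the divisors $q(n_kZ_i-n_iZ_k)$ are principal on $\mathcal C$.
\end{lemma}

\begin{proof}
Identify the algebraic closure of $\CC(I)$ with $\CC$ as an abstract field. A divisor on $\mathcal C$ that becomes principal over this closure is principal, by Hilbert's Theorem 90.

In genus $0$, the map $g^k$ has at most $\delta^k+1$ fixed points, and we can take $q=1$. A theorem of I.\,N.~Baker \cite{Ba} states that a rational function of degree at least $2$ has points of every exact period $k\ge4$. So $n_i\ge1$.

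In genus $1$, the map $g$ is an endomorphism followed by a translation. The endomorphism is multiplication by a complex number $\lambda$ of modulus $\sqrt\delta$. So $g^k$ has $|\lambda^k-1|^2\le3\delta^k$ fixed points. For $k\ge6$ we have
\[
|\lambda^k-1|^2\ge(\delta^{k/2}-1)^2>6\delta^{k/2}\ge\sum_{1\le m\le k/2}3\delta^m ,
\]
so points of exact period $k$ exist. Finally, a class of degree zero fixed by $g_*$ lies in $\ker(\lambda-1)$, a group of order $q=|\lambda-1|^2\le3\delta$.
\end{proof}

\noindent Define linear forms on $\NN$ by $z_i(A)=A\cdot Z_i/n_i$. Then $z_i(F)=1$, and $z_i\circ\phi^*=z_i$ by (\ref{proj}). If $V$ is vertical over $b$, then $z_i(V)$ lies between $\min V$ and $\max V$.

\medskip\noindent Let $G_b\ge0$ be the potential of $\nu_b-[o_b]$ that vanishes at $o_b$. The measure $\phi^*\nu_b-\delta\nu_b$ has mass zero and is supported on any model carrying $\phi^*H$. It therefore vanishes whenever the fibre of that model over $b$ is irreducible. So $a_b=0$, and hence $G_b=0$, for all but finitely many $b$. Put
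\[
\tilde H=\frac Hd+\sum_bG_b .
\]
This class has curvature $[o_b]$ over every $b$, and $\tilde H^2=d^{-2}+\sum_b\int G_b\,d\nu_b>0$.

\begin{proposition}\label{small}
For $i=1,2,3$ we have $z_i(\tilde H)\le5\Lambda^2e^2/d^2$.
\end{proposition}

\begin{proof}
Write $z=z_i$. The class $U=\phi^*H-\delta H$ lies in $F^\perp$, and
\[
|U|^2=\delta(2e-1-\delta)\le e^2 .
\]
Let $\Theta_b$ be the potential of $\phi^*\nu_b-\delta\nu_b$ with $\int\Theta_b\,d\nu_b=0$. Then $U_0=U+d\sum_b\Theta_b$ belongs to the space $\NN_0$ of classes with zero curvature over every $b$. These classes are orthogonal to all vertical divisors, so
\begin{equation}\label{hodge}
|U_0|^2+d^2\sum_ba_b^2=|U|^2\le e^2 .
\end{equation}

The space $\NN_0$ is invariant under $\phi^*$. It is finite-dimensional, because it is carried by any one model: the exceptional curves between two models are vertical. On $\NN_0/\mathbb RF$ the map $\phi^*$ multiplies the norm by $\sqrt\delta$. We can therefore write
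\[
U_0=\phi^*A-A+\gamma F,\qquad A\in\NN_0,\qquad |A|\le\frac{e}{\sqrt\delta-1}.
\]
From $\phi^*H\cdot\phi^*A=\delta H\cdot A$ we get $H\cdot(\phi^*A-A)=-U\cdot\phi^*A/\delta$. By Cauchy--Schwarz this has modulus at most $e^2/(\delta-\sqrt\delta)<2e^2$. Also $H\cdot U_0=H\cdot U=e-\delta$. Hence $|\gamma|\le3e^2/d$.

Since $z\circ\phi^*=z$, we have $z(U)=(1-\delta)z(H)$ and $z(U_0)=\gamma$. Thus
\begin{equation}\label{zH}
(\delta-1)\,z(H)=-\gamma+d\sum_bz(\Theta_b).
\end{equation}
Let $E_b$ be the potential in Lemma \ref{max}(iii) for $o=o_b$. Comparing curvatures, and then values at $o_b$, gives
\[
\Theta_b=G_b\circ\phi-\delta G_b+E_b+\Theta_b(o_b)-G_b(\phi(o_b)).
\]
By Proposition \ref{local}, $E_b\le\Lambda^2a_b^2$ and $\Theta_b(o_b)=\int\Theta_b\,d([o_b]-\nu_b)\le\Lambda a_b^2$. As $G_b\ge0$, we obtain
\[
z(\Theta_b)\le(1-\delta)\,z(G_b)+2\Lambda^2a_b^2 .
\]
Substituting this in (\ref{zH}) and using (\ref{hodge}) gives $(\delta-1)\,d\,z(\tilde H)\le3e^2/d+2\Lambda^2e^2/d$.
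\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $t_i=z_i(\tilde H)$. Choose a model $X$ that carries $\tilde H$ and all the $o_b$, and on which $Z_1,Z_2,Z_3$ are pairwise disjoint curves. From now on we regard the $Z_i$ as divisors on $X$.

\medskip\noindent Let $\zeta_{i,b}$ be the probability measure $c_b(Z_i)/n_i$. Let $L_{i,b}\ge0$ be the potential of $\zeta_{i,b}-[o_b]$ that vanishes at $o_b$. It is zero when the fibre of $X$ over $b$ is irreducible. The classes
\[
\tilde Z_i=\frac{Z_i}{n_i}+\sum_bL_{i,b}
\]
have curvature $[o_b]$ over every $b$. Hence
\[
\tilde H\cdot\tilde Z_i=t_i,\qquad \tilde Z_2\cdot\tilde Z_3=\sum_b\int L_{2,b}\,d\zeta_{3,b}.
\]
By Lemma \ref{periodic}, $\tilde Z_2-\tilde Z_3$ is the class of a vertical divisor. It has zero curvature, so it is a multiple of $F$. As $\tilde Z_2-\tilde H\in F^\perp$, it follows that
\[
(\tilde Z_2-\tilde H)\cdot(\tilde Z_3-\tilde H)=(\tilde Z_2-\tilde H)^2\le0 .
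\]
Since $\tilde H^2>0$, this gives
\begin{equation}\label{cross}
\sum_b\int L_{2,b}\,d\zeta_{3,b}\le t_2+t_3 .
\end{equation}

\noindent Now let $\psi_0$ be a function with divisor $q(n_2Z_1-n_1Z_2)$ on $\mathcal C$. Let $\psi$ be $\psi_0^{n_3}$ divided by the norm of $\psi_0|_{Z_3}$, which is a nonzero element of $\CC(I)$. Then $\psi|_{Z_3}$ has norm $1$. With $M=qn_1n_2n_3\le81\delta^{22}$, the divisor of $\psi$ on $X$ has the form
\[
M\Big(\frac{Z_1}{n_1}-\frac{Z_2}{n_2}+\sum_bV_b\Big),\qquad V_b\text{ vertical over }b .
\]
A principal divisor has zero curvature, so $V_b$ is a potential of $\zeta_{1,b}-\zeta_{2,b}$. Since $Z_3$ misses $Z_1$ and $Z_2$, the order at $b$ of the norm of $\psi|_{Z_3}$ is $MV_b\cdot Z_3$. Thus $\int V_b\,d\zeta_{3,b}=0$, and
\[
V_b=L_{1,b}-L_{2,b}-\int(L_{1,b}-L_{2,b})\,d\zeta_{3,b}\;\le\;L_{1,b}+\int L_{2,b}\,d\zeta_{3,b}.
\]
The right-hand side is non-negative, so it also bounds $\max(V_b,0)$. By symmetry of the inner product, $\int L_{1,b}\,d\nu_b=\int G_b\,d\zeta_{1,b}=z_1(G_b)$.

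\medskip\noindent The degree of $\psi$ is the intersection number of $H$ with its divisor of zeros. It is at least $1$, because $\psi$ is not constant. Using (\ref{cross}) and Proposition \ref{small}, we find
\begin{align*}
1\le\deg\psi&=M\Big(z_1(H)+d\sum_b\int\max(V_b,0)\,d\nu_b\Big)\\
&\le Md\,(t_1+t_2+t_3)\le\frac{15M\Lambda^2e^2}{d}.
\end{align*}
Hence $d\le1215\,e^{24}\Lambda^2$, and so
\[
\log_2d\le11+12j+22j^2\le25j^2 .
\]

\noindent It remains to bound $j$. Since $j$ is minimal in (\ref{j}), we have $2^j\le4e^2(5+50j^2)\le204e^2j^2$. If $j>18\log_2e$, then $j\ge19$ and $2^{8j/9}<204j^2$. The last inequality is false for every $j\ge19$. Therefore $j\le18\log_2e$, and $\log_2d\le8100(\log_2e)^2$. \qed

\section{Determining first integrals of planar rational maps}
In this section we prove Theorem \ref{decide}. The number $\delta$ can be computed by elimination, so the cases $\delta\ge2$ and $\delta=1$ can be treated separately.

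\subsection{Integrals of prescribed degree}
We first recall why a search in a given degree is finite and complete (cf.\ \cite{FV,C1}). If $P/Q$ is a first integral of degree $D$, then coprimality gives
\[
P\circ\Phi=CP,\qquad Q\circ\Phi=CQ,
\]
for a form $C$ of degree $(e-1)D$. Away from the base points of $\phi$, the curve $C=0$ is mapped into the finite set $P=Q=0$. So every irreducible factor of $C$ defines a contracted curve, and divides the Jacobian determinant of $\Phi$.

\medskip\noindent Thus $C=cC_0$, with finitely many choices of $C_0$ and a constant $c$. Fix $C_0$. Nonzero solutions of $P\circ\Phi=cC_0P$ belonging to different values of $c$ are linearly independent. So only finitely many $c$ occur, and they are the common roots of the maximal minors of this linear system. Any solution space of dimension at least two gives a first integral, and every integral of degree $D$ arises in this way.

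\subsection{Non-invertible maps}
Let $I$ be a first integral. By Stein factorization, $I=R(J)$, where $J$ has irreducible general level curve and $\CC(J)$ is the algebraic closure of $\CC(I)$ in $\CC(x,y)$. Hence $J\circ\phi=\tau(J)$ for some rational function $\tau$ with $R\circ\tau=R$. So $\tau$ is a M\"obius map of some finite order $p_0$.

\medskip\noindent There cannot be two algebraically independent integrals. Otherwise $\CC(x,y)$ would be finite-dimensional over the field of integrals, the injective linear map $\phi^*$ would be onto, and $\delta$ would be $1$. Thus $\CC(J)$ does not depend on $I$. The field of integrals is the fixed field of $\tau$ in $\CC(J)$, and is generated by a function of degree $p_0\deg J$.

\medskip\noindent Now $J$ is a primitive integral of $\phi^{p_0}$, a map of degree at most $e^{p_0}$. Theorem \ref{main} gives
\[
\deg J\le2^{8100(p_0\log_2e)^2}.
\]
An automorphism of $\CC$ that fixes the coefficients of $\phi$ preserves $\CC(J)$, so it sends $\tau$ to a conjugate M\"obius map. If $\omega^{\pm1}$ are the multipliers of $\tau$, then $\omega+\omega^{-1}$ therefore lies in the number field. As $\omega$ has order $p_0$, Euler's function of $p_0$ is at most $2\kappa$. This gives $p_0\le8\kappa^2$, and $p_0\le6$ over $\mathbb Q$.

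\medskip\noindent This proves the degree bound in Theorem \ref{decide}. The search of \S3.1, carried out up to that bound, decides whether there is an integral.

\subsection{Birational maps}
This case follows from known results, and we include it to complete the algorithm. By \cite{DF} and \cite{BD}, a birational map $\phi$ over $\overline{\mathbb Q}$ is of one of four types, where conjugacy means birational conjugacy.
\begin{enumerate}
\item $\deg\phi^k$ is bounded. Then $\phi$ has finite order, or is conjugate to $(\alpha x,\beta y)$ or to $(\alpha x,y+1)$.
\item $\deg\phi^k$ grows linearly. Then $\phi$ is conjugate to $(\tau(x),B(x)\cdot y)$, with $\tau$ a M\"obius map and $B\in\mathrm{PGL}_2(\overline{\mathbb Q}(x))$.
\item $\deg\phi^k$ grows quadratically. Then $\phi$ is conjugate to an automorphism of a rational surface that preserves a fibration of genus one.
\item $\deg\phi^k$ grows exponentially.
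\end{enumerate}
We search for integrals of increasing degree. In parallel, we enumerate iterates, conjugacies and fibrations, looking for one of the following certificates that there is no integral.

\medskip\noindent\emph{(a) An integer $k$ with $\deg\phi^k>1+k^2(e-1)$.} If there is an integral, with fibre class $F$, then $\phi^*$ is an isometry of $F^\perp$. Thus $|\phi^{k*}H-H|\le k\,|\phi^*H-H|$. Since $|\phi^{k*}H-H|^2=2(\deg\phi^k-1)$, no such $k$ exists.

\medskip\noindent\emph{(b) A conjugacy to $(\alpha x,\beta y)$ with $\alpha,\beta$ multiplicatively independent, or to $(\alpha x,y+1)$ with $\alpha$ not a root of unity.} These are exactly the cases in which such maps have no integral. Multiplicative relations between algebraic numbers are computable \cite{M}.

\medskip\noindent\emph{(c) An invariant fibration on whose base $\phi$ has infinite order, together with a proof that $\deg\phi^k$ is unbounded.} An integral would give a second invariant fibration. The sum of the two fibre classes would be an invariant class with positive square. By the Hodge index theorem, $\deg\phi^k$ would then be bounded.

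\medskip\noindent Unboundedness can be verified in both relevant types. For an automorphism, it means that the action on the Picard lattice has infinite order. For $(\tau(x),B(x)\cdot y)$ with $\tau$ of infinite order, put $B_k=B(\tau^{k-1}x)\cdots B(x)$. Let $\ell_b(B_k)$ be the order at $b$ of $\det B_k$, when $B_k$ is written with coprime homogeneous entries. The degrees are unbounded if and only if $\sum_b\ell_b(B_k)$ is unbounded. Only finitely many $\tau$-orbits contribute to this sum, and they can be computed from the zeros of $\det B$.
\begin{itemize}
\item On an infinite orbit, choose $b$ and $n$ so that the zeros of $\det B$ in the orbit lie among $b,\dots,\tau^{n-1}b$. The orbit contributes $k\,\ell_b(B_n)+O(1)$.
\item At a fixed point $b$ of $\tau$, the map acts as an isometry of the Bruhat--Tits tree of $\mathrm{PGL}_2$ at $b$. Its $k$th iterate moves the standard vertex by $\ell_b(B_k)$. This sequence is unbounded if and only if $\ell_b(B_2)>\ell_b(B)$.
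\end{itemize}

\noindent A map of finite order has an integral, and so does a map that acts with finite order on the base of a fibration. So a map without an integral has certificate (b) in type 1, certificate (c) in types 2 and 3, and certificate (a) in type 4. One of the two searches therefore stops. This completes the proof of Theorem \ref{decide}. \qed

\section{Detecting first integrals of planar rational maps}
In \cite{C1,C2}, Darboux polynomials are also used to detect parameter values at which a map acquires an integral of a prescribed degree. For non-invertible planar maps, all degrees can now be treated at once.

\begin{corollary}
Consider an algebraic family of rational maps of the plane, defined over $\overline{\mathbb Q}$. The complex parameter values at which the map is dominant, non-invertible and has a primitive first integral form a constructible set. Equations and inequations for this set can be computed.
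\end{corollary}

\begin{proof}
The degrees of the maps in the family have a computable bound. By Theorem \ref{main}, so do the degrees of their primitive integrals. In bounded degree, each of the following is a first-order condition on the coefficients: dominance, $\delta\ge2$, coprimality of $P$ and $Q$, irreducibility of a general member of their pencil, and $(P\circ\Phi)Q=(Q\circ\Phi)P$. Now apply quantifier elimination over $\CC$.
\end{proof}

\noindent The corresponding statement for birational maps is false. Comparing the zeros and poles of an integral along the lines $x=\mathrm{const}$ shows that (\ref{ex}) has no integral when $a$ is irrational, whereas it has one for every positive integer $a$.

\section{Concluding remarks}
We have bounded the degree of primitive first integrals of non-invertible planar maps, and deduced a decision procedure for all dominant planar rational maps. The methods of \cite{FV,C1,C2} work up to a chosen degree. The closest degree bound that we know is due to Cantat, D\'eserti and Xie \cite{CDX}. They bound the degree of the invariant pencil of a \emph{birational} map of type 2 or 3 in terms of the degree of the map. The algorithm of \cite{HLZ} concerns ODEs, and it too applies the Hodge index theorem to components of fibres.

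\medskip\noindent Several ideas in Section 2 have earlier sources. Intersection theory on all blow-ups at once is used for surface maps in \cite{BFJ}, and potential theory on the graph of a fibre in \cite{Z}. The fixed point $\mu$ is an analogue of the equilibrium measure of non-archimedean dynamics. Proposition \ref{local} is a quantitative counterpart of the theorem that this measure has no atoms unless the map has potentially good reduction \cite{FR}. The construction of $\psi$ is modelled on M.~Baker's theorem that potentially good reduction at every place forces isotriviality \cite{Bm}.

\medskip\noindent To our knowledge, the following are new:
\begin{enumerate}
\item A bound for the degree of a primitive first integral of a non-invertible planar map in terms of the degree of the map alone. The bound is explicit and quasi-polynomial.
\item A decision procedure that covers non-invertible as well as birational planar maps, with no prescribed degree.
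\item The detection, in all degrees at once, of the parameter values at which a non-invertible planar map has a primitive first integral.
\end{enumerate}

\noindent The constant $8100$ has not been optimized, and the bound is too large for practical computation. We do not prove a polynomial bound. Preserved measures, isolated second integrals and maps in higher dimensions are not covered.

\end{document}
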